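\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Deforming cone 3--manifolds through collisions]{Deforming hyperbolic cone 3--manifolds\\ through collisions of the singular locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that non-collapsed limits of cone 3--manifolds with cone angles less than $2\pi$ are cone manifolds, provided that the angle defects lie in a finitely generated semigroup, and that the hyperbolic ones of finite volume end in cusps. As a consequence, the cone angles of any closed hyperbolic cone 3--manifold can be increased through every collision of its singular locus. The deformation goes on until the manifold collapses, or is pinched along spheres, or subconverges to a smooth hyperbolic manifold.
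\end{abstract}

\maketitle

\section{Introduction}

This paper is about degenerations of orientable hyperbolic cone 3--manifolds with cone angles less than $2\pi$. Thurston proposed to find the geometric structure of a 3--manifold by starting from a hyperbolic link complement and opening the cone angles along the link. Up to angle $\pi$ this method proves the orbifold theorem (see Cooper--Hodgson--Kerckhoff~\cite{CHK} and Boileau--Leeb--Porti~\cite{BLP}). Between $\pi$ and $2\pi$ the angles can still be changed by a small amount, by work of Hodgson--Kerckhoff~\cite{HK}, Mazzeo--Montcouquiol~\cite{MM}, Montcouquiol~\cite{Mo} and Weiss~\cite{We}. But now singular edges may collide (see Yoshida~\cite{Yo} for an explicit family), and a priori the limit is only an Alexandrov space. We show that collisions do not stop the deformation, if the singular locus is allowed to change.

The singular locus will therefore be a graph. The \emph{defect} of an edge is $2\pi$ minus its cone angle. Two examples explain our hypothesis.

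\begin{exm}
Take the product of $\R$ with a flat plane with two cone points. When the two points merge, the limit has one edge, and its defect is the sum of the two defects.
\end{exm}

\begin{exm}
Doubles of convex polyhedra converge to the double of a round ball, which is not a cone manifold. Here the defects tend to zero.
\end{exm}

Fix positive numbers $\lambda_1,\dots,\lambda_n$, for instance the defects of a given compact cone manifold, and let
\[
\Lambda=\{k_1\lambda_1+\dots+k_n\lambda_n \mid k_j=0,1,2,\dots\}.
\]
This is a closed discrete subset of $[0,\infty)$. A pointed sequence $(X_i,x_i)$ is \emph{non-collapsed} if $\vol B(x_i,1)$ is bounded away from zero. Limits are in the pointed Gromov--Hausdorff sense.

\begin{thm}\label{thm:limit}
Let $(X_i,x_i)$ be a non-collapsed sequence of cone 3--manifolds of curvature $\kappa_i\in[-1,0]$ with defects in $t_i\Lambda$. Assume that $\kappa_i\to\kappa$ and $t_i\to t>0$. Then a subsequence converges to a cone manifold of curvature $\kappa$ with defects in $t\Lambda$.
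\end{thm}

No bound on the number of edges or vertices is assumed. The case $\kappa=0$ covers the rescaled limits that are used to study collapse.

A \emph{cusp} is a warped product $[0,\infty)\times S$ with metric $ds^2+e^{-2s}g_S$, where $S$ is a flat torus or a flat sphere with cone points. In the second case the defects add up to $4\pi$, and we call the cusp \emph{spherical}.

\begin{thm}\label{thm:ends}
A hyperbolic cone 3--manifold of finite volume with defects in $\Lambda$ is the union of a compact set and finitely many cusps.
\end{thm}

A closed hyperbolic cone manifold can be deformed, with the same singular graph, so that all defects are multiplied by any factor $u$ close to $1$. We call this \emph{scaling the defects}. By a \emph{deformation} of $X$ we mean a Gromov--Hausdorff continuous family $X_t$, $T<t\le1$, of hyperbolic cone manifolds homeomorphic to $X=X_1$, with the following property: for every $t$, and for $u<1$ close enough to $1$, $X_{ut}$ is obtained from $X_t$ by scaling the defects by $u$. The volume does not increase as $t$ decreases.

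\begin{thm}\label{thm:main}
Let $X$ be a closed hyperbolic cone 3--manifold with defects in $\Lambda$. There is a deformation $X_t$, $T<t\le1$, with defects in $t\Lambda$, for which one of the following holds.
\begin{enumerate}
\item $T=0$. Along some sequence $t_i\to0$, every non-collapsed limit is a smooth complete hyperbolic manifold of finite volume.
\item $T>0$ and $X_t$ collapses: $\sup_x\vol B(x,1)\to0$ as $t\to T$.
\item $T>0$ and $4\pi\in T\Lambda$. There are non-collapsed limits as $t\to T$. Each such limit $Y$ is non-compact and all its cusps are spherical. Its end compactification is a connected summand of $X$. For $t<T$ close to $T$, this summand has hyperbolic cone structures with defects in $t\Lambda$ that converge to $Y$.
\end{enumerate}
\end{thm}

In case (3) the deformation can be started again on the summand. The times at which this can happen are known in advance, and they accumulate only at $0$.

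\begin{cor}\label{cor:main}
Let $M$ be a closed orientable irreducible 3--manifold with non-zero simplicial volume. Starting from any hyperbolic cone structure on $M$ with cone angles less than $2\pi$, the deformation can be continued on $M$ down to $t=0$, pinching off balls at a discrete set of times. Along some sequence $t_i\to0$, and for suitable base points, it converges to a smooth complete hyperbolic manifold of finite volume.
\end{cor}

Compactness and cusp theorems for angles up to $\pi$ are in \cite{CHK,BLP} and Kojima~\cite{Ko}. For larger angles, Barreto~\cite{Ba} studied non-collapsed limits as Alexandrov spaces. The closest earlier work is by Cooper--Porti~\cite{CP}. In the ends of certain non-compact Euclidean cone manifolds, they show that almost parallel edges merge with additive defects, and they use a broken geodesic in $\mathit{Spin}(3)$ to show that the edges are exactly parallel. Section~\ref{sec:parallel} is a quantitative version of their two arguments. Theorem~\ref{thm:limit} is also analogous to the theorem of Allard--Almgren~\cite{AA} on stationary one dimensional varifolds with discrete densities.

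The proofs use neither Ricci flow nor geometrization. We do not prove that the cusps of the limit at $t=0$ are incompressible, and we do not address global rigidity.

\subsection{Organization of the paper}
Section~\ref{sec:cone} collects basic facts. Sections~\ref{sec:parallel} and~\ref{sec:limits} prove Theorem~\ref{thm:limit}, and Section~\ref{sec:ends} proves Theorem~\ref{thm:ends}. In Section~\ref{sec:local} we extend the local deformation theorem to cusps. The deformation is constructed in Section~\ref{sec:deform}, and Section~\ref{sec:zero} deals with its limit at $t=0$.

\section{Cone manifolds}\label{sec:cone}

A \emph{link} is a 2--sphere of curvature $1$ with finitely many cone points of angle less than $2\pi$. A \emph{cone manifold} $X$ of curvature $\kappa$ is a connected orientable 3--manifold with a complete length metric, in which every point has a neighborhood isometric to a ball about the tip of the $\kappa$--cone over a link. The point is \emph{regular} if the link is round. It lies on an \emph{edge} if the link has two cone points, in which case the link is a suspension. Otherwise it is a \emph{vertex}. We write $X^\reg$ for the regular part and $\Sigma$ for its complement.

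The regular part has a developing map and a holonomy. A \emph{meridian} is a based loop that follows a path to an edge, turns once around it and comes back. Its holonomy is the rotation through the defect about the developed edge, suitably oriented.

Cone manifolds are Alexandrov spaces of curvature $\ge\kappa$. We use freely Toponogov and Bishop--Gromov comparison, convergence of volume and the splitting theorem (see Burago--Gromov--Perelman~\cite{BGP}). For the next lemma compare Panov--Petrunin~\cite{PP}.

\begin{lem}\label{lem:half}
Every point of a link that is not round is at distance $\le\pi/2$ from a cone point.
\end{lem}

\begin{proof}
Assume that $z$ is at distance $R>\pi/2$ from the set of cone points. The set $\{d(z,\cdot)\ge R\}$ is convex and contains all of them. If the injectivity radius at $z$ were less than $R$, there would be a simple geodesic loop of length less than $2\pi$ missing this set. It would bound a disc without cone points, so it would develop to a closed geodesic arc, which is impossible. Hence the link contains a closed hemisphere, and so a simple closed geodesic of length $2\pi$. Round off the cone points, keeping the curvature $\ge1$. This contradicts Toponogov's theorem that such a geodesic exists only in the round sphere.
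\end{proof}

\begin{lem}\label{lem:basic}
Let $Y$ be a non-collapsed limit of cone manifolds $X_i$ of curvature $\kappa_i\to\kappa$ and defects $\ge\delta>0$.
\begin{enumerate}
\item $Y$ is an orientable manifold, and its compact subsets embed in $X_i$ for large $i$.
\item The set $Y^\reg$ of points with round space of directions is open, convex and smooth of curvature $\kappa$. The convergence is smooth on $Y^\reg$, and every other point is a limit of singular points.
\item Every space of directions of $Y$ is a link. If $Y=F\times\R$, then $F$ is a flat surface with cone points. In both cases the defects are $\ge\delta$.
\end{enumerate}
The same holds for non-collapsed limits of blow-ups of $Y$.
\end{lem}

\begin{proof}
Assertion (1) follows from Perelman's stability theorem~\cite{Ka}. The link of a singular point of $X_i$ has area $\le4\pi-2\delta$. By volume comparison, the same bound holds at limits of singular points. Near any other point the $X_i$ have constant curvature and volume bounded below, so they converge smoothly. Convexity is a theorem of Petrunin~\cite{Pe}, which also says that a minimizing geodesic with one end in $Y^\reg$ has regular interior. This proves (2).

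Limits of blow-ups of $Y$, such as tangent cones, are limits of blow-ups of the $X_i$. So the surfaces in (3) have constant curvature away from points of angle $\le2\pi-\delta$. In an Alexandrov surface such points are isolated.
\end{proof}

\section{Almost parallel edges}\label{sec:parallel}

In this section $X_i$ are cone manifolds of curvature $\kappa_i\to0$ with defects $\ge\delta$. We assume that
\[
(X_i,q_i)\to(F\times\R,q),
\]
where $F$ is a flat plane with cone points of total defect $\Theta\in(0,2\pi)$, and $q$ is regular. The factor $\R$ is called vertical. Let $c\in\pi_1(F^\reg,q)$ be freely homotopic to the circle at infinity. By smooth convergence, a loop in $F^\reg$ defines a loop in $X_i^\reg$ for large $i$. Finally, let $\gamma_i$ be a minimizing geodesic of bounded length from $q_i$ to a point $y_i$ of an edge.

We develop from $q_i$. The \emph{direction} of an oriented line is its tangent vector at the point closest to $q_i$, transported to $q_i$.

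\begin{lem}\label{lem:factor}
After passing to a subsequence, there are $k$ and meridians $\mu_{i1},\dots,\mu_{ik}$ at $q_i$, of bounded length and with defects $\theta_{ij}$, such that:
\begin{enumerate}
\item $c=\mu_{i1}\cdots\mu_{ik}$. Each element of $\pi_1(F^\reg,q)$, and also the meridian along $\gamma_i$, is a word in the $\mu_{ij}$ of length bounded independently of $i$.
\item $\sum_j\theta_{ij}\to\Theta$. The holonomy of $\mu_{ij}$ is the rotation through $\theta_{ij}$ about an oriented line whose direction tends to a vertical vector $n$, the same for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
For each cone point of $F$ choose minimizing geodesics from $q_i$ to edge points that converge to a point above it. For one cone point these are the $\gamma_i$. The limit geodesics define meridians in $F^\reg$. Suitable conjugates of these meridians generate $\pi_1(F^\reg,q)$ and have product $c$. Conjugation does not change the limit direction $n$. So it suffices to factor the meridian $m$ of a single cone point, say the one defined by the $\gamma_i$, in such a way that the meridian along $\gamma_i$ is a bounded word in the factors. Let $\Theta_0$ be the defect of this point. We argue by induction on $\lceil\Theta_0/\delta\rceil$.

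By monotonicity of comparison angles, every limit of blow-ups of $X_i$ at $y_i$ is a product $F'\times\R$. In it $\gamma_i$ converges to a ray with the same slope as in $F\times\R$, and in particular this ray is not vertical.

Fix a small $\varepsilon$. Call a scale $r$ \emph{good} if $(r^{-1}X_i,y_i)$ is $\varepsilon$--close to the product of $\R$ with a flat cone, based on the axis. At a good scale a neighborhood of the circle around the axis through the point of $\gamma_i$ at distance $r$ from $y_i$ is regular. This circle, joined to $q_i$ along $\gamma_i$, defines a homotopy class that is locally constant in $r$. A small fixed scale $r_0$ is good for large $i$, and there the class is $m$. Let $r_i$ be the supremum of the scales below $r_0$ that are not good, or $0$ if there are none. Then $r_i\to0$, and the class is $m$ on $(r_i,r_0]$. The holonomy of $m$ determines the defect and the vertical direction at each of these scales, up to a small error. Indeed, continuity in $r$ excludes passing from $(\Theta_0,n)$ to $(2\pi-\Theta_0,-n)$.

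If $r_i=0$ along a subsequence, then $m$ is the meridian along $\gamma_i$ and we are done. Otherwise $r_i^{-1}X_i$ subconverges to $F'\times\R$. The class $m$ is the circle at infinity of $F'$, based at a point of $\gamma_i$. By its holonomy, $F'$ has total defect $\Theta_0$ and the vertical direction is $n$. There are at least two cone points in $F'$, since otherwise the scales near $r_i$ would be good. Each of them has defect $\le\Theta_0-\delta$. The first paragraph and the induction hypothesis, applied to $F'$, give the factorization of $m$.
\end{proof}

\begin{lem}\label{lem:parallel}
Assume in addition that $|\kappa_i|\le\tau_i^2$, where $\tau_i\to0$. Assume that the holonomy of $c$ has rotation angle $\sum_j\theta_{ij}+O(\tau_i^2)$ and translation length $O(\tau_i^2)$. Then the directions of its axis and of the edge at $y_i$, developed along $\gamma_i$, agree up to sign and an error $O(\tau_i)$.
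\end{lem}

\begin{proof}
We drop the index $i$. Let $n_j$ be the direction of the axis of $\mu_j$. Let $u_j\in SU(2)=S^3$ be the lift, at distance $\theta_j/2$ from $1$, of the rotation through $\theta_j$ about $n_j$.

If $\kappa<0$, the holonomy of $\mu_j$ is $e^{\zeta_j}u_je^{-\zeta_j}\in SL_2(\mathbb C)$, with $\zeta_j\in\sqrt{-1}\,\mathfrak{su}(2)$ of size $O(\tau)$. The trace of the product is holomorphic in the $\zeta_j$, and it is real when they lie in $\mathfrak{su}(2)$. Hence its real part is $\tr(u_1\cdots u_k)+O(\tau^2)$. If $\kappa=0$, the $u_j$ are just the linear parts. In both cases all $n_j$ are close to $n$, which fixes the sign of the trace, and we get
\[
d(1,u_1\cdots u_k)=\tfrac12\textstyle\sum\theta_j+O(\tau^2).
\]
Consider the broken geodesic with vertices $1,u_1,u_1u_2,\dots,u_1\cdots u_k$. Its segments have length $\ge\delta/2$. Its total length $\frac12\sum\theta_j$ stays away from $\pi$, and exceeds the distance between its ends by $O(\tau^2)$. So it turns by $O(\tau)$ at each vertex, that is, $|n_j-n_{j+1}|=O(\tau)$.

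It follows that the rotational part of any bounded word in the $\mu_j$ moves $n_1$ by $O(\tau)$. This applies to $c$ and to the meridian along $\gamma_i$. Their rotation angles stay away from $0$ and $2\pi$, so their axes have direction $\pm n_1+O(\tau)$.
\end{proof}

\section{Limits of cone manifolds}\label{sec:limits}

We prove Theorem~\ref{thm:limit}. By Gromov's compactness theorem we may assume that $X_i\to Y$, and Lemma~\ref{lem:basic} applies. Fix a point $p\notin Y^\reg$ with link $Z$, and let $C$ be the $\kappa$--cone over $Z$. We have to show that $Y$ and $C$ are isometric near $p$.

Blow up the tangent cone along the ray over a cone point of $Z$ of defect $\Theta$, and apply Lemma~\ref{lem:factor}. We find that $\Theta$ is a limit of elements of $t_i\Lambda$. So the defects of $Z$ lie in $t\Lambda$.

\subsection{Away from the singular rays}
Let $Z_\varepsilon$ be the complement in $Z$ of the $\varepsilon$--discs about the cone points, with $\varepsilon$ small.

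\begin{lem}\label{lem:away}
A neighborhood of the tip in the $\kappa$--cone over $Z_\varepsilon$, with the tip removed, has a Riemannian isometric embedding $\Phi$ into $Y^\reg$. After blowing up at $p$, it converges to the inclusion in the tangent cone.
\end{lem}

\begin{proof}
Blow-ups of $Y$ at $p$ converge smoothly to the tangent cone on its regular part. By patching the approximations on consecutive dyadic annuli, we embed $(0,r_0)\times Z_{\varepsilon/2}$ in $Y^\reg$, with a metric asymptotic to the cone metric as $r\to0$. A radial curve has finite length, so its development converges to a point $o$. Every loop can be shrunk along it, so the holonomy fixes $o$. Hence the developed distance $f$ to $o$ is a well defined function, with $f/r\to1$ and $\nabla f-\partial_r\to0$.

The holonomy of a boundary circle of $Z_{\varepsilon/2}$ is a rotation about an axis through $o$. Near that boundary, the angle to this axis as seen from $o$ is well defined and constant along $\nabla f$. Remove the collars where this angle is less than $\varepsilon$. For small $f$, what remains is invariant under the flow of $-\nabla f$. So it is a $\kappa$--cone over a spherical surface. This surface does not depend on the scale, hence it equals its limit $Z_\varepsilon$.
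\end{proof}

\subsection{Near a singular ray}
Fix a singular ray of $C$, with defect $\Theta$ and cone angle $\alpha=2\pi-\Theta$. Let $(s,\rho,\vartheta)$ be cylindrical coordinates around it, where $s$ is the position along the ray and $\rho$ is the distance to it. Continue $\Phi$ along each geodesic with $s$ and $\vartheta$ constant, towards the axis. Let $R(s,\vartheta)$ be the value of $\rho$ at which its image first leaves $Y^\reg$, or $0$ if this does not happen for $\rho>0$. Then $R$ is upper semicontinuous, and $\Phi$ is a local isometry on $\{\rho>R\}$. By convergence to the tangent cone, $R=o(s)$ uniformly in $\vartheta$.

\begin{lem}\label{lem:barrier}
$R$ vanishes for small $s$.
\end{lem}

\begin{proof}
Assume that it does not. We shall touch the singular set with a surface that is steeper than Lemma~\ref{lem:parallel} allows.

Given a small $\eta>0$, choose $s_1\le\eta$ so that $R\le\eta^2s$ for $s\le s_1$. Choose a point with $s\le s_1/4$ and $R>0$. Set
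\[
h(\rho)=\frac{\log\rho}{K}+\frac{\rho}{\eta},
\]
with $K\ge1/\eta$ so large that $h(R)-s\ge-s_1/3$ at that point. We have $h(R)-s<-s_1/3$ for $s_1/2\le s\le s_1$, and $h(R)-s\to-\infty$ as $s\to0$. So $h(R)-s$ attains its maximum at some $(s_0,\vartheta_0)$ with $0<s_0<s_1/2$. Put $\tau=R(s_0,\vartheta_0)>0$ and $x=(s_0,\tau,\vartheta_0)$.

The level set of $h(\rho)-s$ through $x$ is a surface of revolution $\rho=b(s)$, and $\Phi$ is defined outside it. We have $0<b'\le\eta$ and $|bb''|\le\eta^2$. Its slope $\sigma=b'(s_0)$ at $x$ satisfies
\begin{equation}\label{eq:slope}
\frac{\sigma}{\tau}=\frac1{1/K+\tau/\eta}\ge\frac1{2\eta}.
\end{equation}
The open ball of radius $\tau/2$ tangent to this surface at $x$ from outside does not meet the surface. By lifting paths, the image of its center is at distance exactly $\tau/2$ from the singular set of $Y$. Let $q$ be the image of the midpoint of the radius that ends at $x$. Geodesics do not branch, so the second half of this radius gives the only shortest path from $q$ to the singular set. Let $c$ be the image of the circle around the axis through this midpoint. Its holonomy is exactly a rotation through $\Theta$.

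Now let $\eta\to0$. Since $\tau/s_0\to0$, the spaces $(\tau^{-1}Y,q)$ subconverge to a product $F\times\R$. By volume comparison with the tangent cone, the angle $\alpha_F$ of $F$ at infinity is at least $\alpha$. The maps $\Phi$ converge to a local isometry into $F^\reg\times\R$, defined on the region $\rho>1$ of the flat model of angle $\alpha$. It preserves the vertical direction, which is the axis of the holonomy of $c$. So it covers the end of $F$, with degree $\alpha/\alpha_F$. Hence $\alpha_F=\alpha$, and $c$ is the circle at infinity of $F$.

For each $\eta$ we choose a very large index $i$, and a point $q_i\in X_i$ close to $q$. Take a shortest path from $q_i$ to the singular locus. It makes an angle $\ge\pi/2$ with every edge at its endpoint. By Lemma~\ref{lem:half}, it is perpendicular to one of them. If the endpoint is a vertex, we move it slightly along that edge. In this way we can arrange that:
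\begin{itemize}
\item $(\tau^{-1}X_i,q_i)\to(F\times\R,q)$;
\item $|t_i-t|\le\tau^2$, and the rescaled holonomy of $c$ in $X_i$ is $\tau^2$--close to the one in $Y$;
\item a minimizing geodesic $\gamma_i$ from $q_i$ reaches an edge at an angle $\pi/2+O(\tau)$, and its initial direction is $\tau$--close to the normal of the surface of revolution.
\end{itemize}
Apply Lemma~\ref{lem:factor}. The sum $\sum_j\theta_{ij}$ lies in $t_i\Lambda$ and tends to $\Theta$. Since $\Lambda$ is discrete, it eventually equals $t_i\Theta/t=\Theta+O(\tau^2)$. So Lemma~\ref{lem:parallel} applies, and $\gamma_i$ is perpendicular to the axis of $c$ up to $O(\tau)$. This means that $\sigma=O(\tau)$, contradicting \eqref{eq:slope}.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:limit}]
We have a local isometry $\Phi$ from the regular part of a ball of $C$ to $Y^\reg$. It extends to a 1--Lipschitz map on the ball. Singular points go to singular points, because arbitrarily small loops around them have non-trivial holonomy. Hence short paths in $Y^\reg$ lift.

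Near the tip we have $d(p,\Phi(x))\ge|x|/2$, so the tip is the only preimage of $p$. By lifting a shortest path to $p$ we get $d(p,\Phi(x))=|x|$. Thus $\Phi$ is a covering between the regular parts of small balls, and these are connected by Lemma~\ref{lem:basic}(2). The degree is one, since $C$ and $Y$ have the same volume density at the tip and at $p$. The regular parts are convex and dense, so $\Phi$ is an isometry near the tip.
\end{proof}

\section{Ends of finite volume}\label{sec:ends}

Let $Y$ be as in Theorem~\ref{thm:ends}. We prove a sharp isoperimetric inequality for its small subsets. As in Schoen--Yau~\cite{SY}, we combine stability with the Gauss--Bonnet formula. The discreteness of $\Lambda$ then turns the estimate into an equality. See Maggi~\cite{Ma} for sets of finite perimeter.

Let $v_0<\vol(Y)/4$ be small. Choose a smooth function $\phi$ on $[0,\vol Y]$ with $\phi(v)=2v$ for $v\le v_0$ and $\phi(v)=0$ for $v\ge4v_0$, such that
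\[
0\le\phi\le4v_0,\qquad|\phi'|\le2,\qquad|\phi''|\le10/v_0.
\]
For $0<a\le1$ consider the functional $\Per(\Omega)-a\phi(\vol\Omega)$. It has a minimizer, because $Y$ has finite volume, and its minimum is $\le0$.

\begin{lem}\label{lem:cross}
The boundary of a minimizer $\Omega$ is smooth in $Y^\reg$, with mean curvature $H=a\phi'(\vol\Omega)$. It misses the vertices. It meets the edges in isolated points, where its tangent cone is the disc orthogonal to the edge.
\end{lem}

\begin{proof}
The first assertion is classical. A neighborhood of a singular point is a cone and is bi-Lipschitz to a Euclidean ball. So the density estimates and the monotonicity formula hold there, with their usual proofs. A blow-up of $\Omega$ is therefore a perimeter minimizing cone in the Euclidean cone over the link $Z$.

Its boundary $P$ contains no singular ray. Otherwise a second blow-up would give a minimizing boundary through the tip of a flat two dimensional cone of angle less than $2\pi$, and this can be shortened. So $P$ is the cone over disjoint closed geodesics in the regular part of $Z$. There is only one, by Gauss--Bonnet.

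On one side of $P$, assume that a set of positive area of normal geodesics stop minimizing the distance to $P$ before length $1$. Push $P$ to that side, to the surface $d(\cdot,P)=\psi$. Here $\psi$ is a radial logarithmic cutoff equal to $1$ on a large ball. The normal exponential map is a local isometry. So we gain a fixed amount of area and lose $O(\int_P|\nabla\psi|^2)$, which is arbitrarily small. This contradicts minimality. By scaling, the normal geodesics minimize forever, on both sides. Hence the cone is $P\times\R$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:horo}
Let $v_0$ be small enough, and let $\Omega$ be a minimizer with non-empty boundary. Then $|H|=2$. Every component $S$ of $\partial\Omega$ is compact and develops into a horosphere.
\end{lem}

\begin{proof}
We have $A=\area(S)\le4v_0$. The surface $S$ is complete, and its crossing points with $\Sigma$ have zero capacity. So we may use the constant function in the second variation, and we get
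\[
\int_S|\II|^2\le2A+|\phi''|A^2=O(v_0).
\]
By Lemma~\ref{lem:cross}, a crossing with an edge of defect $\theta$ is a cone point of $S$ with the same defect. Since $S$ has finite area and integrable curvature, Huber's theorem (see Hulin--Troyanov~\cite{HT}) shows that it has finite type and that
\[
2\pi\chi(S)-\sum\theta=\int_S(\det\II-1)=O(v_0).
\]
The left hand side lies in the closed discrete set $\{2\pi k-\lambda\mid k\le2,\ \lambda\in\Lambda\}$. So it vanishes when $v_0$ is small. But $\det\II\le H^2/4\le1$. Hence $S$ is umbilic with $|H|=2$. It is then flat with cone points of positive defect. Having finite area, it is compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ends}]
For $a<1$ we have $|H|<2$, so by Lemma~\ref{lem:horo} the minimum of the functional is $0$. The same then holds for $a=1$.

Let $\gamma$ be a ray, and consider the horoballs $\Omega_s=\bigcup_rB(\gamma(r),r-s)$. Their volume $V(s)$ is positive and tends to $0$ as $s\to\infty$. Volume comparison gives $V(s+s')\ge e^{-2s'}V(s)$ for $s'>0$. By the coarea formula, $\Per(\Omega_s)\le2V(s)$ for almost every $s$. Fix such an $s$ with $V(s)<v_0$. Then $\Omega_s$ is a minimizer for $a=1$, and $\Per(\Omega_s)=2V(s)$.

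By Lemma~\ref{lem:horo} its boundary is horospherical. The inward normal geodesics sweep out $\Omega_s$, with Jacobian $e^{-2r}$ at distance $r$. The equality $V(s)=\Per(\Omega_s)/2$ forces almost all of them, and so all of them, to minimize forever. Hence the closure of $\Omega_s$ is a cusp.

Thus every end of $Y$ is a cusp, and in particular is isolated. The space of ends is compact, so it is finite.
\end{proof}

\section{Local deformations}\label{sec:local}

In this section $Y$ is a hyperbolic cone manifold that is the union of a compact set and finitely many cusps, possibly none.

\begin{prop}\label{prop:local}\
\begin{enumerate}
\item Assume that all cusps of $Y$ are spherical. For $u<1$ close to $1$, the end compactification of $Y$ has a hyperbolic cone structure $Y_u$ with the same singular edges and with defects multiplied by $u$. It depends smoothly on $u$. As $u\to1$, $Y_u\to Y$ and $\vol Y_u\to\vol Y$.
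\item Up to isometry, there are only countably many such $Y$, with cusps of either kind, that have defects in $\Lambda$.
\end{enumerate}
\end{prop}

Without cusps this follows from \cite{MM,Mo,We}. We give a proof that covers cusps. It rests on the Bochner identity of Calabi and Weil, as does~\cite{HK}.

\subsection{Infinitesimal rigidity}
By subdividing a Dirichlet domain, we triangulate $Y$ with finitely many geodesic tetrahedra. Each has at most one ideal vertex, and $\Sigma$ lies in the 1--skeleton. The 0--simplices are called \emph{nodes}. Let $\ell=(\ell_e)$ be the lengths of the 1--simplices, measured up to a fixed horosphere in each cusp. Nearby values of $\ell$ define metrics with defects $\theta(\ell)=(\theta_e)$ along the 1--simplices. The derivative $L=\partial\theta/\partial\ell$ is symmetric, by Schl\"afli's formula.

Let $K_f$ be the space of variations of $\ell$ obtained by moving the regular nodes, and by sliding along $\Sigma$ the nodes that lie on edges. Let $K_c$ be the space obtained by changing the horospheres.

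\begin{lem}\label{lem:kernel}
$\ker L=K_f+K_c$.
\end{lem}

\begin{proof}
Let $\dot\ell\in\ker L$. It defines a class in $H^1(Y^\reg;E)$, where $E$ is the flat bundle of Killing fields. It suffices to show that this class vanishes. Indeed, the holonomy is then constant to first order, and the velocity of each developed node is invariant under its local holonomy. At a cusp this only allows a change of horosphere. At a vertex the velocity is zero. Otherwise it would define a height function on the link whose critical points, including all cone points, are maxima and minima, and the link would be a suspension.

We identify $E$ with $TY\otimes\mathbb C$, the real part being the infinitesimal rotations. The flat connection is $d_v\sigma=\nabla_v\sigma+\sqrt{-1}\,v\times\sigma$, and on sections $d^*d=\nabla^*\nabla+2$.

Since $\dot\theta=0$, the class vanishes on meridians. So it has local representatives that vanish near the edges. On a ball centered at a regular point or an edge point, we take $0$. Near a vertex, we pull back a form on the link with values in the rotations about the vertex. Its norm is $O(1/r)$. In a cusp, we pull back a form on the cross section with values in the parabolic Killing fields. Its norm is bounded. On overlaps the differences have bounded primitives, so a partition of unity gives a global representative in $L^2$. We minimize its norm by adding differentials of $H^1$ sections. The result is a form $\omega=a+\sqrt{-1}\,b$ in $L^2$ with $d\omega=0$ and $d^*\omega=0$.

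In an orthonormal frame put $a_j=a(e_j)$, $(Ta)_{kj}=e_k\times a_j-e_j\times a_k$ and $Sa=\sum e_j\times a_j$. The equations for $\omega$ are
\[
d^\nabla a=Tb,\qquad d^\nabla b=-Ta,\qquad\dv a=-Sb,\qquad\dv b=Sa.
\]
They imply that the vector field $W^k=\sum_j\langle(Tb)_{kj},a_j\rangle-\langle Sb,a_k\rangle$ satisfies
\[
\dv W=|Ta|^2+|Tb|^2+|Sa|^2+|Sb|^2.
\]
In dimension three $T$ is injective. So $\omega=0$ will follow if the boundary terms vanish when we integrate against cutoff functions. In the cusps they do, since $\omega\in L^2$. We let the cutoff at the edges shrink first, and then the one at the vertices.

\emph{Edges.} Near an edge point $\omega=d\sigma$, with $\sigma\in H^1$ and $\nabla^*\nabla\sigma+2\sigma=0$. Then $|\sigma|$ is subharmonic, hence bounded, and $|\nabla\sigma|=O(1/\rho)$ at distance $\rho$ from the edge. Let $\partial_z$ be the Killing field of translation along the edge. By difference quotients, the iterated Lie derivatives of $\sigma$ along $\partial_z$ are $H^1$ solutions too, so they are bounded.

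As $|\nabla\partial_z|=O(\rho)$, the function $\langle\sigma,\partial_z\rangle$ has bounded Laplacian on each disc orthogonal to the edge. Its gradient is therefore bounded, because the first exponent $2\pi/\alpha$ of harmonic functions on a cone of angle $\alpha<2\pi$ exceeds $1$. So only the component of $\omega$ whose argument and value are both orthogonal to $\partial_z$ can be unbounded. Two such components contribute nothing to the radial part of $W$, which is a sum of triple products. The boundary term for a tube $N_\rho$ of radius $\rho$ is thus
\[
O\Bigl(\rho^{-1}\int_{N_\rho}|\omega|\Bigr)=O\bigl(\|\omega\|_{L^2(N_\rho)}\bigr)\to0.
\]

\emph{Vertices.} Let $r$ be the distance to a vertex. Write $\omega=\eta+d\sigma$, where $\sigma\in H^1$ and $\eta$ is pulled back from the harmonic representative on the link. The form $\eta$ takes values in the rotations about the vertex, so $|\operatorname{Im}\eta|=O(r|\eta|)$. It is coclosed for the parallel metric on $E$ defined by the vertex, so $|d^*\eta|=O(|\eta|)$. Thus $\nabla^*\nabla\sigma+2\sigma\in L^2$, and $\sigma$ is bounded by Moser iteration.

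Test the inequality $\Delta|\sigma|^2\ge2|\nabla\sigma|^2-O(|\eta|)$ against truncations of the radial Green function. We get $\int|\nabla\sigma|^2/r<\infty$. Therefore, on the shell between the radii $r$ and $2r$, the quantity $r^{-1}\int|a|^2$ is bounded and $r^{-1}\int|b|^2\to0$. The boundary term is $O(r^{-1}\int|a||b|)\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
Represent the vertices of each tetrahedron by vectors in Minkowski space, with a null vector for an ideal vertex. Then $\ell$ gives the off-diagonal entries of the Gram matrix. For each cusp $c$, replace the diagonal entry $0$ by $-s_c$. The dihedral angles are analytic in $(\ell,s)$, and the vertex is finite when $s_c>0$. The sum of the three dihedral angles at such a vertex is $\pi$ when $s_c=0$, and has positive derivative in $s_c$. By Gauss--Bonnet,
\begin{equation}\label{eq:cusp}
\sum_{e\ni c}\theta_e(\ell,s)=2\pi\chi_c-s_cA_c(\ell,s),\qquad A_c>0,
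\end{equation}
where $\chi_c$ is the Euler characteristic of the cross section.

Let $\ell^0,\theta^0$ be the data of $Y$, and put $w=\theta(\ell,s)-u\theta^0$. We claim that, as $(\ell,s,u)\to(\ell^0,0,1)$,
\begin{equation}\label{eq:bianchi}
\langle w,k\rangle=o(|w|)\qquad\text{for each }k\in K_f.
\end{equation}
Let $v_e$ be the directions of the 1--simplices at a node of $Y$. At a regular node, a product of rotations through the small angles $w_e$ is trivial. So $\sum w_ev_e=o(|w|)$. At a node on an edge, let $1$ and $2$ label the singular 1--simplices. The same relation expresses the inverse of the second meridian as the first one times small rotations. Comparing rotation angles, we get $w_2=w_1+\sum_{e\ne1,2}w_e\langle v_e,v_1\rangle+o(|w|)$. These two identities are \eqref{eq:bianchi}.

By \eqref{eq:bianchi}, the image of the differential of $\theta(\ell,s)$ lies in $K_f^\perp$. By Lemma~\ref{lem:kernel} it contains $(K_f+K_c)^\perp$, and by \eqref{eq:cusp} it is all of $K_f^\perp$. The implicit function theorem gives a curve $(\ell(u),s(u))$ along which $w\in K_f$. Then \eqref{eq:bianchi} forces $w=0$. If $u<1$ and $\chi_c=2$, then \eqref{eq:cusp} gives $s_c>0$. This proves (1).

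For (2), fix the triangulation and $\theta^0$, for which there are countably many choices. Near $\ell^0$, the solutions of $\theta(\ell,0)=\theta^0$ lie in a submanifold with tangent space $\ker L$. By Lemma~\ref{lem:kernel}, moving the nodes and horospheres inside $Y$ fills a neighborhood of $\ell^0$ in this submanifold. So the isometry type is locally constant on the set of solutions, and this set is separable. \qed

\section{Increasing the cone angles}\label{sec:deform}

Put $m(X)=\sum\theta_e\ell_e$, the sum over the singular edges of defect times length. Along a deformation the volume is continuous. By Schl\"afli's formula its left derivative is $m(X_t)/2t$. So the volume is monotone, and
\begin{equation}\label{eq:schlafli}
\int_T^1m(X_t)\,\frac{dt}{t}\le2\vol X.
\end{equation}

By Proposition~\ref{prop:local}(1) and Zorn's lemma, $X$ has a maximal deformation $X_t$, $T<t\le1$, with defects in $t\Lambda$. The case $T=0$ is treated in Section~\ref{sec:zero}. Assume that $T>0$ and that $X_t$ does not collapse. Let $Y$ be a non-collapsed limit along a sequence $t_i\to T$. By Theorems~\ref{thm:limit} and~\ref{thm:ends}, $Y$ belongs to the set $\mathcal Y$ of hyperbolic cone manifolds of finite volume with defects in $T\Lambda$, and its ends are cusps. By Proposition~\ref{prop:local}(2), $\mathcal Y$ is countable.

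\begin{lem}\label{lem:noncompact}
$Y$ is not compact.
\end{lem}

\begin{proof}
Assume that it is. The function $d_{GH}(X_t,Y)$ is continuous and tends to $0$ along $t_i$. If it did not tend to $0$ as $t\to T$, then for every small $\varepsilon$ there would be a limit in $\mathcal Y$ at distance exactly $\varepsilon$ from $Y$. This contradicts countability. So $X_t\to Y$, and $Y$ is homeomorphic to $X$ by the stability theorem. Setting $X_T=Y$ and scaling its defects, we extend the deformation. This contradicts maximality.
\end{proof}

A \emph{tube} is an embedded standard neighborhood of a closed geodesic, which may be regular or a singular circle.

\begin{lem}\label{lem:tube}
In the regular part of a closed hyperbolic cone manifold, let $S$ be an embedded torus that develops into a horosphere or into a surface equidistant from a geodesic. Then the second case holds, and the convex side of $S$ is a tube.
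\end{lem}

\begin{proof}
Move $S$ by parallel tori towards its convex side. These tori are strictly convex, so they cannot touch themselves from that side. They cannot touch $S$ from behind either: in the equidistant case their largest principal curvature exceeds that of $S$, and in the horospherical case they would coincide with $S$ while having smaller area.

Assume that they reach a singular point. By Lemma~\ref{lem:half}, some edge there makes an angle $\le\pi/2$ with the outer normal. By strict convexity this edge enters the region already swept out, which is regular. This is impossible.

Since the manifold is compact, the tori must shrink to an axis. The completion is a manifold, so it is a tube.
\end{proof}

\begin{lem}\label{lem:notorus}
All cusps of $Y$ are spherical.
\end{lem}

\begin{proof}
For $t$ near $T$ the cone angles of $X_t$ are bounded below. Indeed, they have the form $2\pi-t\lambda$, where $\lambda$ ranges over the finitely many elements of $\Lambda$ with $T\lambda<2\pi$.

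A maximal tube of radius $R>1$ in $X_t$ persists under small changes of $t$, by smooth convergence on a collar and Lemma~\ref{lem:tube}. Its meridian stays in the same homology class, since the holonomy varies continuously and the cone angles are bounded below. The radius and the flat boundary torus vary continuously.

Assume that $Y$ has a torus cusp, and let $S_\infty$ be the boundary torus of the maximal cusp. By Lemma~\ref{lem:tube}, $X_{t_i}$ has a maximal tube of radius $R_i\to\infty$ whose boundary torus tends to $S_\infty$. In the space of marked flat tori, the boundaries of maximal cusps of members of $\mathcal Y$ form a countable set. Choose a small ball $\mathcal B$ about $S_\infty$ whose boundary misses this set.

Follow the $i$-th tube as $t$ decreases from $t_i$. While its boundary torus stays in $\mathcal B$, the length $\alpha\sinh R$ of its meridian changes by a bounded factor. So $|R-R_i|$ stays bounded, independently of $i$. If the torus reached $\partial\mathcal B$ for infinitely many $i$, a limit at those times would have a maximal cusp with boundary in $\partial\mathcal B$. Hence, for all large $i$, the $i$-th tube survives for all $t\in(T,t_i]$, with boundary in $\mathcal B$ and radius $R_i+O(1)$.

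It follows that $X_t$ has arbitrarily many distinct tubes with boundary in $\mathcal B$, when $t$ is close to $T$. Shrink them by a fixed distance $d>2$, so that their boundaries have diameter less than $1$. If two of the shrunken tubes met, the boundary of one would lie in the other original tube, and they would have the same axis. So they are disjoint. Their volumes are bounded below, and this contradicts $\vol X_t\le\vol X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} when $T>0$]
If $X_t$ does not collapse, then $Y$ has a spherical cusp by Lemmas~\ref{lem:noncompact} and~\ref{lem:notorus}. So $4\pi\in T\Lambda$. A compact core of $Y$ is bounded by spheres and embeds in $X$, by Lemma~\ref{lem:basic}(1). Thus the end compactification of $Y$ is a connected summand of $X$. The last assertion of (3) is Proposition~\ref{prop:local}(1).
\end{proof}

\section{The limit at $t=0$}\label{sec:zero}

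If $T=0$, then \eqref{eq:schlafli} gives a sequence $t_i\to0$ with $m(X_{t_i})\to0$. So the following proposition completes the proof of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:smooth}
A non-collapsed limit $Y$ of hyperbolic cone manifolds $X_i$ with $m(X_i)\to0$ is a smooth hyperbolic manifold.
\end{prop}

\begin{proof}
Let $p\in Y$, and let $p_i\to p$ be regular points. The cut locus of $p_i$ is a totally geodesic 2--complex containing $\Sigma$. For generic $r$, the sphere $S_r$ of radius $r$ about $p_i$ is a closed orientable surface. It consists of round pieces that meet along circular \emph{creases}. Write its area as $\omega(r)\sinh^2r$. The function $\omega$ is non-increasing and $\le4\pi$.

At a point of a crease, let $2\zeta$ be the angle between the two shortest paths to $p_i$. Choose $r_0\le1$ so small that $Y$ is close to its tangent cone at $p$ at all scales below $2r_0$. By angle comparison, given $r_1>0$, we have $\zeta\le\pi/6$ for $r\in[r_1,r_0]$ and large $i$. Also $\omega(r_0)$ is bounded away from zero. We work in this range of radii, and $C$ denotes universal constants.

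The creases carry total curvature $-G$, where
\[
G=2\coth r\int\tan\zeta\,ds=-\omega'\sinh r\cosh r.
\]
Let $D(r)$ be the sum of the defects of $S_r$ at the points where it meets the 1--skeleton of the cut locus. Gauss--Bonnet reads
\begin{equation}\label{eq:GB}
\omega-G+D=2\pi\chi(S_r)\in4\pi\mathbb Z.
\end{equation}
We control $G$ and $D$ with the continuous, piecewise analytic function
\[
J(r)=\frac1{\sinh r}\int\sin\zeta\cos\zeta\,ds,
\]
which is comparable to $G$.

Consider a face of the cut locus whose plane develops at distance $h$ from $p_i$. Then $\sin\zeta=\sinh h/\sinh r$. The face contributes $\Psi\sin\zeta\cos^2\zeta/\cosh h$ to $J$, where $\Psi$ is the angle that its crease subtends at the center of the circle. The factor $\sin\zeta\cos^2\zeta$ decreases with $r$. So $J'$ is at most the contribution of the moving endpoints of the creases.

Consider a point of $S_r$ on a 1--cell of the cut locus, with defect $\theta\ge0$. The shortest paths to $p_i$ make a common angle $\beta<\pi/2$ with the 1--cell. Let $2\psi_1,\dots,2\psi_k$ be the angles between consecutive ones, measured around the 1--cell. With $\psi_0=\theta/2$ we have $\sum_{j\ge0}\psi_j=\pi$. On the $j$-th face $\sin\zeta=\sin\beta\sin\psi_j$, and the endpoint shortens the crease at the rate $\tan\beta\cos\psi_j/\cos\zeta$. So this point contributes
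\[
-\frac{\sin^2\beta}{\cos\beta}\sum_{j\ge1}\sin\psi_j\cos\psi_j\le-\frac{Q-\theta}{\cos\beta}
\]
to $J'\sinh r$. Here $Q$ is the area of the plane polygon with central angles $2\psi_0,\dots,2\psi_k$, inscribed in a circle of angular radius $\beta$ on the unit sphere.

The defect of $S_r$ at this point is $2\pi-2\sum_{j\ge1}a_j$, where $a_j\in[0,\pi]$ and $\tan a_j=\cos\beta\tan\psi_j$. By polar duality, $2\pi-2\sum_{j\ge0}a_j$ is the area of the radial projection of the polygon to the sphere, namely $\int\cos\beta\,|w|^{-3}\,dw$. This area is at most $8Q/\cos\beta$. Indeed, if the polygon has diameter $\le1/2$, then $|w|\ge1/2$ on it. Otherwise it lies in a strip of width $4Q$, and the integral along any line is at most $2/\cos\beta$. Since $a_0\le\theta$, the defect lies between $0$ and $8Q/\cos\beta+2\theta$. Therefore
\[
J'\sinh r+\frac D8\le2\sum\frac{\theta}{\cos\beta}.
\]
The integral of the right hand side over $r$ is at most $2m(X_i)$. So for $r_1\le r'\le r\le r_0$,
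\begin{equation}\label{eq:J}
G(r)+\int_{r'}^{r}D\le C\Bigl(G(r')+\frac{m(X_i)}{r_1}\Bigr).
\end{equation}

Given $\varepsilon>0$, take $r_1=e^{-1/\varepsilon}r_0/2$. Since $\int G\,dr/r\le C$, there is $r'\in[r_1,r_0/2]$ with $G(r')\le C\varepsilon$. By \eqref{eq:J}, the integral of $G+D$ over $[r_0/2,r_0]$ is at most $C\varepsilon$ for large $i$. Since $\omega$ is bounded away from zero, \eqref{eq:GB} shows that $\omega\to4\pi$ in $L^1$ on this interval. By monotonicity, $\omega\to4\pi$ on $(0,r_0)$. Thus $B(p,r_0)$ has the volume of a hyperbolic ball. By the equality case of volume comparison, $Y$ is hyperbolic near $p$.
\end{proof}

It remains to see that the simplicial volume keeps the topology in the thick part.

\begin{lem}\label{lem:simplicial}
There is $\varepsilon>0$ with the following property. Let $X$ be a closed hyperbolic cone manifold. Let $B_j\subset X$ be topological balls, possibly none, at mutual distance $>1$ and with boundaries of diameter $<\varepsilon$. If $\vol B(x,1)<\varepsilon$ for all $x$ outside their interiors, then $X$ has zero simplicial volume.
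\end{lem}

\begin{proof}
By the generalized Margulis lemma of Breuillard--Green--Tao~\cite{BGT}, there is a universal $r<1/10$ such that the fundamental group of every ball of radius $5r$ has virtually nilpotent image in $\pi_1X$.

Crush each $B_j$ to a point. Balls of radius $r$ in the quotient have three dimensional Hausdorff content $O(\varepsilon)$. When $\varepsilon$ is small, Papasoglu's theorem~\cite{Pa} says that the quotient has Urysohn 2--width at most $r$. So it has an open cover of multiplicity $\le3$ by sets of diameter $\le2r$. The preimage of each set lies in a ball of radius $5r$, together with at most one $B_j$ whose boundary is in that ball. So the pulled back cover is amenable, and Gromov's vanishing theorem~\cite{Gr} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Lemma~\ref{lem:simplicial}, every hyperbolic cone structure on $M$ has a point with $\vol B(x,1)\ge\varepsilon$. This excludes case (2) of Theorem~\ref{thm:main}.

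In case (3) take $t_i\to T$. The volume is bounded. So, after passing to a subsequence, all such points lie in the embedded compact cores of finitely many limits $Y_j$, whose mutual distances tend to infinity. We cut the cusps so deep that the boundary spheres have diameter less than $\varepsilon$. Each of these spheres bounds a ball in $M$. If each core were contained in a ball bounded by one of its own spheres, the maximal ones among these balls would contradict Lemma~\ref{lem:simplicial}. So the complement of some core is a union of balls, and the end compactification of this $Y_j$ is $M$.

We continue from $Y_j$ by Proposition~\ref{prop:local}(1) and Theorem~\ref{thm:main}. The volume does not increase at this step. The times with $4\pi\in t\Lambda$ accumulate only at $0$, so the process reaches every $t>0$, and \eqref{eq:schlafli} holds on $(0,1]$. Choose $t_i\to0$ with $m(X_{t_i})\to0$, and base points with $\vol B(x_i,1)\ge\varepsilon$. Proposition~\ref{prop:smooth} concludes the proof.
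\end{proof}

\end{document}
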